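\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\OO}{\mathcal O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}

\title{Perverse Equivalences and Rouquier's Conjecture:\\ Principal $2$-Blocks}
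\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Rouquier's conjecture extends Brou\'e's conjecture to blocks whose hyperfocal subgroup, rather than defect group, is abelian. We construct the predicted derived equivalence for principal $2$-blocks of all finite groups, and for all blocks with Klein four hyperfocal subgroup. For odd $p$ we obtain it for principal blocks when the non-abelian composition factors have cyclic Sylow $p$-subgroups or are $\PSL_2(p^n)$. The problem is to make an equivalence compatible with automorphisms of $p$-power order. We measure the obstruction by a list of parameters, modelled on those of a cyclotomic Hecke algebra, and show that they either vanish or can be perturbed to zero by perverse equivalences.
\end{abstract}

\section{Introduction}

Brou\'e's conjecture says nothing about blocks with non-abelian defect groups, and in general such a block is not derived equivalent to its Brauer correspondent. Rouquier \cite[A.2]{Ro2} proposed that what matters is Puig's \emph{hyperfocal subgroup} $Q$ of the defect group: if $Q$ is abelian, then a block of $G$ should be derived equivalent to its Brauer correspondent in $N_G(Q)$. For the principal block, $Q$ is a Sylow $p$-subgroup of $O^p(G)$. Our main result settles this case at the prime $2$. Throughout, $\OO$ is the ring of Witt vectors of an algebraically closed field of characteristic $p$.

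\begin{thm}\label{thm:two}
Let $p=2$, and let $G$ be a finite group whose principal block has abelian hyperfocal subgroup $Q$. The principal blocks of $\OO G$ and $\OO N_G(Q)$ are derived equivalent.
\end{thm}

This is the case $H=O^2(G)$ of the following statement, in which the quotient $G/H$ is arbitrary.

\begin{thm}\label{thm:normal}
Let $H$ be a normal subgroup of a finite group $G$, with an abelian Sylow $p$-subgroup $Q$. If $p$ is odd, assume that each non-abelian composition factor of $H$ either has cyclic Sylow $p$-subgroups or is $\PSL_2(p^n)$ for some $n$. The principal blocks of $\OO G$ and $\OO N_G(Q)$ are derived equivalent.
\end{thm}

For the smallest non-trivial hyperfocal subgroup at the prime $2$ we can deal with all blocks.

\begin{thm}\label{thm:klein}
Let $B$ be a block of $\OO G$ whose hyperfocal subgroup $Q$ is a Klein four group. Then $B$ is derived equivalent to its Brauer correspondent in $N_G(Q)$.
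\end{thm}

Rouquier asks in addition that the equivalence be \emph{basic} in the sense of Puig. We do not prove this refinement: our theorems concern the conjecture in its derived form.

We now describe the method. The known cases of Brou\'e's conjecture are usually compatible with automorphisms of order prime to $p$, but Rouquier's conjecture is about automorphisms of order divisible by $p$. For these there is an obstruction, a $2$-cocycle with values in the centre of the block, and it can be non-trivial even for cyclic defect groups (Example \ref{ex:ree}).

Our treatment of it comes from Craven's study of cyclic unipotent blocks \cite{Cr}. There an equivalence is recorded by the parameters of a cyclotomic Hecke algebra, one for each non-exceptional character, which should be the eigenvalues of the Frobenius map on the cohomology of a Deligne--Lusztig variety. Craven shows that the standard equivalence is one of an infinite family of perverse equivalences, and that adding $2$ to the perversity of some simple modules amounts to \emph{perturbing} the parameters \cite[\S\S6.4, 12]{Cr}. Now a field automorphism of order $p$ acts on such a variety as a $p$th root of the Frobenius map, so one expects these parameters to be exactly the obstruction above.

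Following this hint, we attach parameters directly to an equivalence and a $p$-group of automorphisms, with no variety present, whenever the local block is that of a Frobenius group with abelian kernel $Q$ and abelian complement. If $Q$ is not cyclic then they are forced to vanish. If $Q$ is cyclic then they are confined to a finite cyclic group, and Craven's perturbations move each one by a generator of that group. In both cases an equivariant equivalence exists.

Section \ref{sec:setup} defines the obstruction, and Section \ref{sec:previous} reviews earlier results. The parameters are introduced in Section \ref{sec:parameters} and perturbed in Section \ref{sec:perturb}. We prove Theorem \ref{thm:klein} in Section \ref{sec:klein}, treat simple groups in Section \ref{sec:simple}, and deduce Theorem \ref{thm:normal} in Section \ref{sec:principal}.

\section{General Setup and Preliminaries}\label{sec:setup}

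Let $k$ and $K$ be the residue field and field of fractions of $\OO$, and $\sigma$ its Frobenius automorphism. Our proofs use the fact that $\OO$ is unramified; the theorems pass to larger rings, and to $k$, by extension of scalars. An \emph{order} is an $\OO$-algebra $D$ that is free of finite rank, and we write $kD$ and $KD$ for $k\otimes D$ and $K\otimes D$. A tilting complex for $kD$ lifts uniquely to $D$, compatibly with endomorphism rings \cite{Ri1}, and the lift is the restriction of a two-sided tilting complex \cite{Ke}. If a $p$-group $R$ acts on $D$ then $D(R)$ is the Brauer quotient. Standard block theory may be found in \cite{Li,Th}.

Let $\Gamma$ be a finite group. Let $A=\bigoplus A_\gamma$ and $A'=\bigoplus A'_\gamma$ be $\Gamma$-graded orders with a unit in every degree, and write $D=A_1$ and $N=A'_1$. Let $X$ be a two-sided tilting complex of $(D,N)$-bimodules. Its automorphism group in the derived category of bimodules is $Z(N)^\times$.

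\begin{defn}
The complex $X$ is \emph{invariant} if there are isomorphisms $f_\gamma:X\otimes_NA'_\gamma\to A_\gamma\otimes_DX$ in the derived category of bimodules, for all $\gamma\in\Gamma$. It is \emph{equivariant} if it is quasi-isomorphic to the restriction of a complex of modules for $\bigoplus_\gamma A_\gamma\otimes(A'_{\gamma^{-1}})^\op$.
\end{defn}

If $X$ is invariant, take $f_1=1$ and define $\alpha(\gamma,\delta)\in Z(N)^\times$ by
\[(1\otimes f_\delta)(f_\gamma\otimes1)=f_{\gamma\delta}\,(\alpha(\gamma,\delta)\otimes1).\]
This is a $2$-cocycle, whose class $\alpha(X)\in H^2(\Gamma,Z(N)^\times)$ does not depend on the $f_\gamma$. Write $A'_\alpha$ for $A'$ with the new product $a*b=\alpha(\gamma,\delta)ab$, where $a\in A'_\gamma$ and $b\in A'_\delta$. The next lemma is essentially due to Marcus \cite{Ma2}.

\begin{lem}\label{lem:crossed}
Let $X$ be invariant. There is an equivalence $D^b(A)\to D^b(A'_\alpha)$ that becomes $\RHom_D(X,-)$ after restriction to $N$. If $\alpha(X)$ is trivial then $X$ is equivariant.
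\end{lem}
\begin{proof}
Take the terms of $X$ to be projective over $D$. The complex $T=A\otimes_DX$ is a perfect generator, and
\[\RHom_A(T,T)=\bigoplus_\gamma\RHom_D(X,A_\gamma\otimes_DX)\cong\bigoplus_\gamma A'_\gamma,\]
where $a\in A'_\gamma$ corresponds to $x\mapsto f_\gamma(x\otimes a)$. Thus $T$ is a tilting complex, and $\End(T)^\op=A'_\alpha$ by the definition of $\alpha$. Let $\mathcal E$ be the opposite of the dg endomorphism algebra of $T$. The maps $\mathcal E\leftarrow\tau_{\leq0}\mathcal E\to A'_\alpha$ are $\Gamma$-graded quasi-isomorphisms of dg algebras under $N$. Hence $\tilde X=T\otimes^{\mathbf L}_{\tau_{\leq0}\mathcal E}A'_\alpha$ is a complex of graded $(A,A'_\alpha)$-bimodules, and $T\to\tilde X$ is a quasi-isomorphism of graded $(A,N)$-bimodules. The functor $\RHom_A(\tilde X,-)$ is the required equivalence. If $\alpha(X)$ is trivial we may choose $\alpha=1$, and the component of $\tilde X$ of degree $1\in\Gamma$ shows that $X$ is equivariant.
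\end{proof}

We say that $X$ \emph{lifts} a bimodule $M$ if they are isomorphic modulo perfect complexes of bimodules.

\begin{lem}\label{lem:invariant}
Suppose that $D$ and $N$ are blocks of positive defect, and that $M$ is an equivariant bimodule inducing a stable equivalence of Morita type between them.
\begin{enumerate}
\item Suppose that $k\otimes M$ is lifted by a two-sided tilting complex over $k$ whose indecomposable summands, as a complex of left $kD$-modules, are permuted up to isomorphism by $\Gamma$. Then $M$ is lifted by an invariant two-sided tilting complex.
\item Let $X$ be an invariant two-sided tilting complex lifting $M$. If $\alpha(X)$ restricts trivially to a Sylow $p$-subgroup of $\Gamma$, then $X$ is equivariant.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Lift the one-sided complex to $\OO$, and extend it to a two-sided tilting complex $X_1$ for $D$ and some order $N_1$. Modulo perfect complexes, $X_1^{-1}\otimes_DM$ is an $\OO$-free bimodule $J_1$ with no projective summand. Its reduction has no projective summand either, and is stably isomorphic to an invertible bimodule. So it is invertible, and hence so is $J_1$. Thus $X=X_1\otimes_{N_1}J_1$ is a two-sided tilting complex lifting $M$.

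The complex $A_\gamma\otimes_DX\otimes_NA'_{\gamma^{-1}}$ also lifts $M$, and on the left it has the same indecomposable summands as $X$. It is therefore $X\otimes_NJ$ for an invertible bimodule $J$ that is stably isomorphic to $N$. Both $J$ and $N$ are indecomposable and non-projective, so $J\cong N$.

(ii) We have $Z(N)^\times=k^\times\times(1+J(Z(N)))$. The cohomology of the second factor is detected on a Sylow $p$-subgroup. Modulo perfect complexes, the $f_\gamma$ differ from the structure maps of $M$ by units of the stable centre of $N$. So $\alpha$ becomes a coboundary in this non-zero quotient of $Z(N)$, and hence in $k^\times$.
\end{proof}

\section{Previous Work and Known Cases}\label{sec:previous}

If $G$ itself has abelian Sylow $2$-subgroups then Theorem \ref{thm:two} amounts to Brou\'e's conjecture for principal $2$-blocks. This is known, by work of Rickard, Rouquier, Okuyama, Gollan--Okuyama and Marcus that is assembled in \cite[\S4]{CR}, and we use their equivalences for simple groups as input. Our reduction to simple groups follows Fong--Harris \cite{FH} and Marcus \cite{Ma1}, who consider extensions of degree prime to $p$.

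For non-abelian defect groups, most general results concern characters. Watanabe \cite{Wat} counted the characters of a block with cyclic hyperfocal subgroup, and Hu and Zhou found an isotypy when moreover the defect group is abelian modulo $Q$ (see the introduction of \cite{HZZ}). Principal blocks whose defect group has a cyclic subgroup of index $p$ were studied by Holloway, Koshitani and Kunugi \cite{HKK} and by Okuyama \cite{Ok2}. For Klein four hyperfocal subgroups, Tasaka \cite{Ta} proved that the two blocks in Theorem \ref{thm:klein} have the same number of simple modules.

The closest work to ours is that of Hu, Zhang and Zhou \cite{HZZ}. They determine Puig's hyperfocal subalgebra up to derived equivalence when $Q$ is cyclic or Klein four, and obtain Theorem \ref{thm:klein} when the defect group is abelian. Passing from the hyperfocal subalgebra to the block, for non-abelian defect groups, requires control of the class $\alpha(X)$.

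\section{The Parameters of an Equivalence}\label{sec:parameters}

In this section and the next, $Q\neq1$ is an abelian $p$-group, and $E\neq1$ is an abelian group of order $e$ acting freely on $Q\setminus\{1\}$ by automorphisms. Let $N=\OO[Q\rtimes E]$. Let $R$ be a $p$-group that acts on $Q\rtimes E$, normalizing $E$, and also on an order $D$. We take $A=D\rtimes R$ and $A'=N\rtimes R$, and $X$ denotes an invariant two-sided tilting complex.

Let $I$ be the set of linear characters of $E$, with $0\in I$ the trivial one. For $i\in I$, let $\varepsilon_i\in\OO E$ be the corresponding idempotent, $\chi_i$ the corresponding linear character of $N$, and $R_i$ the stabilizer of $i$ in $R$. The indecomposable projective $N$-modules are the $N\varepsilon_i$, each free of rank one over $\OO Q$. We identify $K_0(N)$ with $\Z I$. The Cartan matrix is $(\delta_{ij}+m)$, where $m=(|Q|-1)/e$.

Write $\Lambda=(\OO Q)^E$, and $\hat Q$ for the sum of the elements of $Q$. Inspecting class sums gives $Z(N)=\Lambda+\hat Q\cdot\OO E$. Hence $z\in Z(N)$ acts on $N\varepsilon_i$ as multiplication by some $\lambda_i(z)\in\Lambda$, and $Z(N)$ is identified with the ring of families $(\lambda_i)\in\Lambda^I$ whose entries are congruent modulo $\OO\hat Q$. Setting $U=1+\OO\hat Q$, we get an $R$-equivariant isomorphism
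\begin{equation}\label{eq:centre}
Z(N)^\times\cong\Lambda^\times\times\prod_{i\neq0}U,\qquad z\mapsto\bigl(\lambda_0(z),(\lambda_i(z)/\lambda_0(z))_{i\neq0}\bigr).
\end{equation}
As $\hat Q^2=|Q|\hat Q$ and $|Q|>2$, the map $c\mapsto\exp(c\hat Q)$ is an isomorphism $\OO\to U$.

\begin{defn}
For $i\neq0$, the \emph{parameter} $\beta_i(X)$ is the image of $\alpha(X)|_{R_i}$, under $\lambda_i/\lambda_0$, in $H^2(R_i,U)\cong H^2(R_i,\OO)\cong\Hom(R_i,K/\OO)$.
\end{defn}

For an arbitrary order there is no reason for the parameters to be constrained. We will use the following features of blocks. Call a subgroup of $R$ \emph{relevant} if it is an intersection of some of the $R_i$; note that $R=R_0$ is relevant. The \emph{$p$-rank} of an integer matrix or form is its rank modulo $p$.

\begin{hyp}\label{hyp}
\leavevmode
\begin{enumerate}
\item The order $D$ is a permutation $\OO R$-module, all projective right $D$-modules have rank divisible by $p$, and some simple $kD$-module has dimension prime to $p$.
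\item For each relevant subgroup $R'$, the Cartan matrix of $D(R')$ has $p$-rank at least $|I^{R'}|-1$.
\end{enumerate}
\end{hyp}

If $j\in D^{R'}$ is an idempotent then $Dj$ is a $D\rtimes R'$-module, with $R'$ acting by conjugation.

\begin{lem}\label{lem:cartan}
Suppose that $D$ is a permutation $\OO R'$-module. On the span of the classes $[Dj]$, for idempotents $j\in D^{R'}$, the Cartan form of $D$ has $p$-rank at least that of the Cartan matrix of $D(R')$.
\end{lem}
\begin{proof}
The summand $jDj'$ of $D$ is a permutation $\OO R'$-module. Its rank is therefore congruent modulo $p$ to the dimension of its Brauer quotient $\Br(j)D(R')\Br(j')$. Every idempotent of $D(R')$ lifts to $D^{R'}$.
\end{proof}

The next proof adapts the familiar use of determinants to extend a character of degree prime to $p$.

\begin{prop}\label{prop:det}
Under Hypothesis \ref{hyp}, the image of $\alpha(X)|_{R_i}$ under $\lambda_i$ is trivial in $H^2(R_i,(\OO Q)^\times)$, for every $i\in I$.
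\end{prop}
\begin{proof}
Let $R'$ be relevant. Each $n=(n_i)\in(\Z I)^{R'}$ gives an $R'$-equivariant homomorphism $d_n=\prod\lambda_i^{n_i}:Z(N)^\times\to(\OO Q)^\times$. Let $V$ be the group of those $n$ for which $d_n$ kills $\alpha(X)|_{R'}$. We prove that $V=(\Z I)^{R'}$ by induction on $|R'|$; the case $R'=R_i$ then gives the result.

If $n$ is the sum over the orbit of a point $i$ not fixed by $R'$, then $d_n(\alpha)$ is the corestriction of $\lambda_i(\alpha)$ from $R'\cap R_i$, so $n\in V$ by induction. Also $V$ contains $|R'|(\Z I)^{R'}$. It therefore suffices to show that $V$ maps onto $\bar V=\F_p[I^{R'}]$, the quotient of $(\Z I)^{R'}$ by $p$ and the non-trivial orbit sums.

Let $Y$ be a module for $(N\rtimes R')_\alpha$ that is projective over $N$, of class $n$. Then $Y$ is free over $\OO Q$, and $z\in Z(N)^\times$ has determinant $d_n(z)$ on it. Each $r\in R'$ acts semilinearly on the top exterior power of $Y$, multiplying a fixed generator by a unit $c_r$, and
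\[c_r\cdot{}^rc_s=d_n(\alpha(r,s))\,c_{rs}.\]
Hence $n\in V$. A bounded complex of $(N\rtimes R')_\alpha$-modules that is perfect over $N$ is quasi-isomorphic to a bounded complex of such modules $Y$, as one sees by truncating a projective resolution. By Lemma \ref{lem:crossed}, $V$ thus contains the class of $\RHom_D(X,Dj)$ for every idempotent $j\in D^{R'}$.

The Cartan form descends to $\bar V$, because a non-trivial orbit sum pairs with an invariant class to give a multiple of $p$. Derived equivalences preserve Cartan forms, so by Lemma \ref{lem:cartan} the form has rank at least $\dim\bar V-1$ on the image of $V$. It remains to find in this image a non-zero vector of the radical.

Let $v\in V$ be the class of $\RHom_D(X,D)$. By Hypothesis \ref{hyp}(i), the class $[D]$, and hence $v$, is non-zero modulo $p$ and lies in the radical of the Cartan form modulo $p$. A vector in the kernel of $(\delta_{ij}+m)$ has all its entries equal, so no entry of $v$ is divisible by $p$. As $0\in I^{R'}$, the image of $v$ in $\bar V$ is the required vector.
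\end{proof}

To go further we use the commutative case of the integral logarithm of Oliver and Taylor \cite{Ol}.

\begin{thm}\label{thm:parameters}
Assume Hypothesis \ref{hyp}.
\begin{enumerate}
\item The class $\alpha(X)$ is trivial if and only if all of the $\beta_i(X)$ vanish.
\item If $Q$ is not cyclic then all of the $\beta_i(X)$ vanish.
\item If $Q$ is cyclic then $R_i=R$, and $\beta_i(X)$ lies in the cyclic group $\Hom(R/C_R(Q),\Q_p/\Z_p)$.
\end{enumerate}
\end{thm}
\begin{proof}
The norm $(\OO Q)^\times\to\Lambda^\times$ for the action of $E$ is $R$-equivariant, and is the $e$th power on $\Lambda^\times$. So Proposition \ref{prop:det} shows that $\lambda_0(\alpha)$ is already trivial in $H^2(R,\Lambda^\times)$. Now (i) follows from \eqref{eq:centre} and Shapiro's lemma.

Let $\Psi$ be the ring endomorphism $\sum a_xx\mapsto\sum\sigma(a_x)x^p$ of $\OO Q$. Since $\Psi(u)\equiv u^p\bmod p$, the formula
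\[\mathcal L(u)=\tfrac1p\log\bigl(u^p/\Psi(u)\bigr)\]
defines an $\Aut(Q)$-equivariant homomorphism $(\OO Q)^\times\to\OO Q$. We have
\begin{equation}\label{eq:log}
\mathcal L(\exp(c\hat Q))=c\hat Q-\tfrac1p\sigma(c)\Psi(\hat Q).
\end{equation}
By Proposition \ref{prop:det}, $\beta_i$ dies in $H^2(R_i,(\OO Q)^\times)$. It is therefore killed by the coefficient in \eqref{eq:log} of any $R_i$-fixed element of $Q$, viewed as an additive function of $c$.

If $Q$ has rank $\ell$ then the coefficient of the identity is $c-p^{\ell-1}\sigma(c)$. For $\ell\geq2$ this is an automorphism of the group $\OO$, which proves (ii).

If $\ell=1$ then $\Aut(Q)$ is abelian, so $R$ centralizes $E$. Here $\beta_i$ is killed by $1-\sigma$, so it takes values in $(K/\OO)^\sigma=\Q_p/\Z_p$. The coefficient of a generator of $Q$ in \eqref{eq:log} is $c$, so the same argument applied to $C_R(Q)$ shows that $\beta_i$ vanishes on $C_R(Q)$. Finally $p$ is odd, as $E\neq1$, so $R/C_R(Q)$ is cyclic.
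\end{proof}

\section{Perturbing the Parameters}\label{sec:perturb}

In this section $Q=\langle x\rangle$ is cyclic. We first show that the parameters really can be non-zero.

\begin{example}\label{ex:ree}
Let $p=3$ and $S=\SL_2(8)$, and let $R$ be the group of field automorphisms, so that $|Q|=9$ and $e=2$. The principal block has two indecomposable projectives, $Y=\OO[\mathbb P^1(\F_8)]$ and $Y'$. The standard tilting complex is $T=Y'\oplus(Y'\to Y)$, with $Y'$ in degree $0$. The functor $\RHom(T,-)$ sends $\OO$ to $L[1]$ and $Y/\OO$ to $L'$, where $L$ and $L'$ are the two $N$-lattices of rank one. Thus
\[\Ext^1_{\OO S}(Y/\OO,\OO)\cong\Ext^2_N(L',L)\cong H^2(Q,\OO)\cong\OO/9\OO.\]
The left-hand side is generated by the class of $Y$, so is fixed by $R$. However, $R$ acts faithfully on $H^2(Q,\OO)$, and trivially on every $\OO R$-lattice of rank one. So this equivalence is not equivariant.
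\end{example}

We repair this with the simplest of the perturbations in \cite{Cr}, which adds $2$ to the perversity of a single simple module. We need it in the form of a complex of bimodules.

View $E$ as a subgroup of $\Z_p^\times$, acting on $\OO[[x-1]]$. The ring of invariants is $\OO[[z]]$, where $z=\prod_{w\in E}(x^w-1)=\pm(x-1)^e+\cdots$. It follows that $\Lambda$ is generated by the image of $z$, and that $k\Lambda=k[z]/(z^{m+1})$. The ring $\Lambda\otimes\Lambda$ acts on $N\varepsilon_i\otimes\varepsilon_iN$, and we write $z_1=z\otimes1$ and $z_2=1\otimes z$. For $i\neq0$ set
\[\Phi_i=\Bigl(N\varepsilon_i\otimes\varepsilon_iN\xrightarrow{\;z_1-z_2\;}N\varepsilon_i\otimes\varepsilon_iN\xrightarrow{\;\mathrm{mult}\;}N\Bigr),\]
with $N$ in degree $0$. Grant \cite{Gr} proves that this construction gives a perverse self-equivalence for any symmetric $k$-algebra and any projective module with endomorphism ring $k[z]/(z^{m+1})$. By Nakayama's lemma, $\Phi_i$ is then a two-sided tilting complex over $\OO$. It lifts the bimodule $N$.

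\begin{prop}\label{prop:perturb}
The complex $\Phi_i$ is invariant under all automorphisms of $Q\rtimes E$ that normalize $E$. There is an element $\tau\in H^2(R,U)$ of order $|R:C_R(Q)|$ such that, for every invariant $X$,
\[\beta_j(X\otimes_N\Phi_i)=\beta_j(X)+\delta_{ij}\tau\qquad(j\neq0).\]
\end{prop}
\begin{proof}
Such an automorphism $r$ centralizes $E$ and sends $x$ to $x^{t_r}$ for some integer $t_r$. It sends $z$ to a power series $h_r(z)=t_r^ez+\cdots$. Let $u_r\in\Lambda\otimes\Lambda$ be the image of the power series $(h_r(z_1)-h_r(z_2))/(z_1-z_2)$; it is a unit, with augmentation $t_r^e$. Define $\rho_r$ to be $y\mapsto{}^ry$ in degrees $0$ and $-1$, and $y\mapsto u_r\cdot{}^ry$ in degree $-2$. This is an $r$-semilinear automorphism of the complex $\Phi_i$, which proves invariance. For the group $R$, the class $\alpha(\Phi_i)^{\pm1}$ is represented by the automorphisms $\eta(r,s)=\rho_r\rho_s\rho_{rs}^{-1}$.

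We compute these over $K$. As $K\Lambda$ is separable and generated by $z$, the element $z_1-z_2$ vanishes on the diagonal factor of $K\Lambda\otimes K\Lambda$ and is invertible on its complement. Hence $K\Phi_i$ has cohomology $KN\varepsilon_iKN$ in degree $-2$, the sum of the $\chi_j$ with $j\neq i$ in degree $0$, and nothing else. In particular $\Phi_i$ induces the identity on $Z(N)$, so $\alpha(X\otimes_N\Phi_i)=\alpha(X)\alpha(\Phi_i)$. Moreover
\[\chi_j(\eta(r,s))=1\quad(j\neq i),\qquad\chi_i(\eta(r,s))=(t_rt_s/t_{rs})^e.\]
The augmentation identifies $U$ with $1+|Q|\OO$, and $\lambda_j/\lambda_0$ with $\chi_j/\chi_0$. So only the $i$th parameter changes. Up to sign, it changes by the image of $r\mapsto t_r^e$ under the connecting map
\[\Hom\bigl(R,(\OO/|Q|\OO)^\times\bigr)\to H^2(R,1+|Q|\OO).\]
This map is injective, because $\OO^\times$ has no element of order $p$. The homomorphism $r\mapsto t_r^e$ has order $|R:C_R(Q)|$, since $e$ is prime to $p$.
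\end{proof}

\begin{cor}\label{cor:cyclic}
Under Hypothesis \ref{hyp}, there is a tensor product $\Phi$ of copies of the $\Phi_i$ such that $\alpha(X\otimes_N\Phi)$ is trivial.
\end{cor}
\begin{proof}
Being a difference of two parameters, $\tau$ lies in the cyclic group of Theorem \ref{thm:parameters}(iii), and its order shows that it is a generator. We can thus move the parameters to zero one at a time, and apply Theorem \ref{thm:parameters}(i).
\end{proof}

\section{Klein Four Hyperfocal Subgroups}\label{sec:klein}

Here $p=2$, $Q\rtimes E=\mathfrak A_4$ and $N=\OO\mathfrak A_4$. Say that an order $D$ has \emph{Klein type} if, for some finite extension $\OO'$ of $\OO$, the algebra $\OO'\otimes D$ is Morita equivalent to $\OO'\mathfrak A_4$ or to the principal block of $\OO'\mathfrak A_5$.

\begin{lem}\label{lem:klein}
Let $A$ and $A'$ be as in Section \ref{sec:setup}, with $D$ of Klein type and $N=\OO\mathfrak A_4$. If the simple $kD$-modules and the simple $kN$-modules form isomorphic $\Gamma$-sets, then there is an invariant two-sided tilting complex of $(D,N)$-bimodules.
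\end{lem}
\begin{proof}
In the $\mathfrak A_4$ case, let $T$ be the sum of the three indecomposable projective $D$-modules. In the $\mathfrak A_5$ case call them $Y_0,Y_1,Y_2$, where $Y_0$ is singled out by having an endomorphism ring of rank $4$, and let $T$ be the lift of Rickard's tilting complex $Y_1\oplus Y_2\oplus(Y_1\oplus Y_2\to Y_0)$ from \cite[\S3]{Ri2}. This is the elementary perverse tilt for the $\Gamma$-stable subset $\{1,2\}$, so in both cases $\Gamma$ permutes the summands of $T$ as it permutes the simple modules. The order $N_1=\End(T)^\op$ satisfies $\OO'\otimes N_1\cong\OO'\mathfrak A_4$.

Let $\varepsilon_0,\varepsilon_1,\varepsilon_2$ be orthogonal primitive idempotents of $N_1$. For $i\neq j$ let $a_{ij}$ generate the rank one module $\varepsilon_iN_1\varepsilon_j$. In $\OO'Q$ the two non-trivial eigenspaces of $E$ have generators $v,w$ with $v^2=2w$, $w^2=2v$ and $vw=4-\hat Q$. Hence $\varepsilon_i$ and $a_{ij}a_{ji}$ form a basis of $\varepsilon_iN_1\varepsilon_i$, and up to units
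\[a_{ij}a_{jl}=2a_{il},\qquad a_{ij}a_{ji}a_{ij}=4a_{ij}\qquad(i,j,l\text{ distinct}),\]
since these statements can be checked over $\OO'$. The $a_{ij}$ generate a direct factor $M_3(K)$ of $KN_1$, with complement $K^3$. Choose its matrix units so that $E_{01}=a_{01}/2$ and $E_{12}=a_{12}/2$. By the relations, $N_1$ has basis $\varepsilon_i$, $4E_{ii}$, $2E_{ij}$.

The same applies to $N$, and the description is symmetric in the indices. So there is an isomorphism $N_1\cong N$ inducing any given bijection of simple modules. Choose a $\Gamma$-equivariant bijection, and let $X$ be the resulting two-sided complex. Then $A_\gamma\otimes_DX\otimes_NA'_{\gamma^{-1}}$ is the twist of $X$ by an automorphism of $N$ that fixes all simple modules, and we may assume that it fixes the $\varepsilon_i$. Such an automorphism is determined by the units by which it multiplies $E_{01}$ and $E_{12}$, so it is conjugation by some $\sum c_i\varepsilon_i$. Thus $X$ is invariant.
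\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:klein}]
Let $P$ be a defect group of $B$, with fusion system $\mathcal F$, and let $B'$ be the Brauer correspondent in $N_G(Q)$. As $Q$ is abelian and strongly closed, it is normal in $\mathcal F$. The block of $C_G(Q)$ attached to $\mathcal F$ is nilpotent \cite[Proposition 4.2]{Pu}. By the K\"ulshammer--Puig theorem \cite{KP}, $B'$ is Morita equivalent to a twisted group algebra of a group $L$ with $\mathcal F=\mathcal F_P(L)$ and $L/C_P(Q)\cong\Aut_{\mathcal F}(Q)$, the twist being inflated from this quotient. The quotient is $C_3$ or $\mathfrak S_3$, so the twist is trivial.

Let $E$ be a Sylow $3$-subgroup of $L$. Then $O^2(L)=Q\rtimes E\cong\mathfrak A_4$, and the Frattini argument gives $L=Q\rtimes(E\rtimes R)$, where we may take $P=Q\rtimes R$. The subgroup $C=C_R(Q)$ is the kernel of the action of $R$ on $\mathfrak A_4$. It is normal in $L$, and $|R:C|\leq2$. The relevant subgroups are $R$ and $C$.

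Let $A$ be a source algebra of $B$. By \cite[Theorem 1.8]{Pu} it has a \emph{hyperfocal subalgebra}: a $P$-stable subalgebra $D$, containing the image of $Q$, with $A=D\rtimes R$. By \cite[Theorem 1.2]{HZZ}, $D$ has Klein type. Hypothesis \ref{hyp}(i) holds, because $D$ is a summand of $A$ both as an $R$-module and as a right $Q$-module, and a source algebra has a simple module of dimension prime to $p$ \cite[\S44]{Th}.

We claim that the Cartan matrix $c$ of $D(C)$ has $2$-rank at least $2$. As $C$ is fully centralized, the algebra $A(C)=\bigoplus_{r\in C_R(C)}D(C)r$ is Morita equivalent to a block of $kC_G(C)$ with the fusion system of $C_L(C)$ \cite[\S8.7]{Li}. Factoring out the central subgroup $Z(C)$ gives a crossed product $\bar A$ of $D(C)$ with $C_R(C)/Z(C)$. It is Morita equivalent to a block with the fusion system of $C_L(C)/Z(C)$, and this group is $\mathfrak A_4$ or $\mathfrak S_4$.

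In the first case $\bar A=D(C)$, and $c$ has elementary divisors $1,1,4$ \cite[Chapter 12]{Li}. In the second case $\bar A=D(C)\oplus D(C)r$, and the Cartan matrix of $\bar A$ has elementary divisors $1,8$ \cite{Br}. It therefore has an odd diagonal entry. Primitive idempotents of $D(C)$ remain primitive in $\bar A$, so this entry is $c(j,j)+c(j,{}^rj)$ for one of them, $j$. Then $j$ and ${}^rj$ are not conjugate in $D(C)$, and the corresponding minor $c(j,j)^2-c(j,{}^rj)^2$ of $c$ is odd. This proves the claim. If $R\neq C$ then $|I^R|=1$, so Hypothesis \ref{hyp}(ii) holds.

Suppose that $C$ moves one of the three simple $kD$-modules. Then $K_0(D)^C$ is spanned by one fixed class and one orbit sum of length $2$, so the Cartan form has $2$-rank at most $1$ on it. This contradicts the claim and Lemma \ref{lem:cartan}. So $R$ acts on the simple $kD$-modules through $R/C$, as it does on $I$. The numbers of orbits on these two sets are the numbers of simple modules of $B$ and $B'$, which are equal by \cite{Ta}. The two $R$-sets are thus isomorphic.

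Lemma \ref{lem:klein} now provides an invariant complex $X$, and $\alpha(X)$ is trivial by Theorem \ref{thm:parameters}. By Lemma \ref{lem:crossed}, $A$ is derived equivalent to $N\rtimes R=\OO L$.
\end{proof}

\section{The Simple Groups}\label{sec:simple}

Let $S$ be a non-abelian simple group with an abelian Sylow $p$-subgroup $Q\neq1$. Write $L=N_S(Q)$, $\hat S=\Aut(S)$, $\hat L=N_{\hat S}(Q)$ and $\Gamma=\Out(S)$. Let $D=\OO Sb$ and $N=\OO Lb'$ be the principal blocks, so that $N=\OO[Q\rtimes E]$ with $E=L/C_S(Q)$. We take $A=\OO\hat Sb$ and $A'=\OO\hat Lb'$. An equivariant complex is then represented by a bounded complex of lattices for
\[\Delta_S=\{(g,l)\in\hat S\times\hat L\mid gS=lS\}.\]

\begin{defn}
The group $S$ is \emph{good} if there is an equivariant two-sided tilting complex $X$ such that, for some even $n$, the $k\Gamma$-module $\Ext^n_{\OO[S\times L]}(X,k)$ has a trivial composition factor.
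\end{defn}

The second condition will serve to match up principal blocks, and in our cases it costs nothing.

\begin{lem}\label{lem:normalize}
If there is an equivariant two-sided tilting complex, and either $\Gamma$ is abelian or $Q$ is cyclic, then $S$ is good.
\end{lem}
\begin{proof}
Let $C=\RHom_{\OO S}(X,k)$, a complex of $kN$-modules, so that $\Ext^n_{\OO[S\times L]}(X,k)=H^n(Q,C)^E$. Since $\Ext^*_{kN}(C,C)\cong H^*(S,k)$, the support variety of $C$ is the whole of that of $Q$. Hence $H^*(Q,C)$ has non-zero generic fibre over the polynomial ring $H^*(Q,k)_{\mathrm{red}}$. The group $E$ acts faithfully on this ring, so by Galois descent $H^n(Q,C)^E\neq0$ for infinitely many $n$.

If $\Gamma$ is abelian then these modules have one-dimensional composition factors. If $Q$ is cyclic then $C$ is stably isomorphic to an indecomposable, hence uniserial, module, and so $H^n(Q,C)^E$ has dimension at most one for large $n$. In either case we can shift $X$, and twist it by a linear character of $\Gamma$, to get a trivial composition factor in even degree.
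\end{proof}

\begin{thm}\label{thm:simple}
The group $S$ is good if $Q$ is cyclic, if $S=\PSL_2(p^n)$, or if $p=2$.
\end{thm}
\begin{proof}
In all cases below, $Q$ is cyclic or $\Gamma$ is abelian, so it is enough to find an equivariant complex.

Let $\tilde E$ be a $p$-complement in $L$. By transfer $C_Q(E)=1$, so the Frattini argument shows that $N_{\hat L}(\tilde E)$ is an extension of $\tilde E$ by $\Gamma$. A Sylow $p$-subgroup $R$ of it maps isomorphically onto one of $\Gamma$, and over $R$ the algebras $A$ and $A'$ restrict to $D\rtimes R$ and $N\rtimes R$. Hypothesis \ref{hyp}(i) is clear. By Brauer's third main theorem, $D(R')$ is the principal block of $kC_S(R')$ for every $R'\leq R$. If $Q$ is a trivial intersection subgroup, then the $\Delta_S$-module $M=b\OO Sb'$ induces a stable equivalence of Morita type.

\medskip\noindent\emph{The case where $Q$ is cyclic.} Here $Q$ is a trivial intersection subgroup \cite{Bl}, and by \cite{Ro1} the bimodule $k\otimes M$ is lifted by a two-sided tilting complex with two terms. The minimal projective resolution of the trivial lattice is Green's walk on the Brauer tree: its terms are indecomposable, and every indecomposable projective occurs. So $\Gamma$ fixes each of them. A two-term tilting complex is determined by the classes of its summands in $K_0$ \cite[Theorem 5.5]{AIR}, and hence Lemma \ref{lem:invariant}(i) gives an invariant $X$ lifting $M$.

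The only relevant subgroup is $R$. The group $C_S(R)$ contains the subgroup of $Q$ of order $p$, and by coprime action it induces the whole of $E$ on it. Its principal block is therefore a cyclic block with $e$ simple modules, whose Cartan matrix has $p$-rank $e-1$. So Hypothesis \ref{hyp} holds. The complex $X\otimes_N\Phi$ of Corollary \ref{cor:cyclic} is still $\Gamma$-invariant, by Proposition \ref{prop:perturb}, and it still lifts $M$. It is equivariant by Lemma \ref{lem:invariant}(ii).

\medskip\noindent\emph{The case $S=\PSL_2(p^n)$ with $n\geq2$.} Again $Q$ is a trivial intersection subgroup, and $E$ is cyclic and acts freely. Okuyama \cite{Ok1} lifts $k\otimes M$ to a two-sided tilting complex. On the left, his complex is obtained by a sequence of elementary two-term tilts, each at a set of simple modules that is closed under the Frobenius twist (see also \cite{Ma2,Yo}). Diagonal automorphisms fix all simple modules, so $\Gamma$ permutes the summands at every stage. Lemma \ref{lem:invariant}(i) gives an invariant $X$ lifting $M$.

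We may take $R$ to consist of field automorphisms. For $R'\leq R$ we then have $C_S(R')=\PSL_2(q_0)$ for some power $q_0$ of $p$. The principal block of this group has $(q_0-1)/\gcd(2,p-1)=|I^{R'}|$ simple modules. Non-trivial $p$-regular elements have centralizers of order prime to $p$, so only one elementary divisor of the Cartan matrix is divisible by $p$. Thus Hypothesis \ref{hyp} holds, and $X$ is equivariant by Theorem \ref{thm:parameters} and Lemma \ref{lem:invariant}(ii).

\medskip\noindent\emph{The remaining cases with $p=2$.} By Walter's theorem \cite{Wal} and the identification of the groups of Ree type, $S$ is $\PSL_2(q)$ with $q\equiv\pm3\bmod8$, or $J_1$, or ${}^2G_2(q)$.

For $\PSL_2(q)$ we have $L=\mathfrak A_4$, and $D$ has Klein type \cite[Chapter 12]{Li}. The group $\Gamma$ is cyclic of twice odd order. On both sides its involution swaps the two non-trivial simple modules, and its odd part necessarily fixes them. Lemma \ref{lem:klein} gives an invariant $X$. The relevant subgroups are $R$ and $1$, and Hypothesis \ref{hyp}(ii) holds since $|I^R|=1$ and the Cartan matrix of $D$ has $2$-rank $2$. So $\alpha(X)|_R$ is trivial by Theorem \ref{thm:parameters}. As $H^2(\Gamma,k^\times)=0$, the class $\alpha(X)$ is trivial.

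For $J_1$ and ${}^2G_2(q)$ there is a splendid Rickard complex over $k$ \cite[\S4]{CR}, and it lifts to $\OO$ \cite[Theorem 5.2]{Ri2}. We have $\Out(J_1)=1$. For ${}^2G_2(q)$ the group $\Gamma$ has odd order, and is generated by a field automorphism centralizing $Q$. By Alperin's theorem on isomorphic blocks \cite{Al}, $D$ and $N$ map isomorphically onto the principal blocks of $\hat S$ and $\hat L$. So every complex of $(D,N)$-bimodules extends to $\hat S\times\hat L$, and in particular to $\Delta_S$.
\end{proof}

\section{Principal Blocks}\label{sec:principal}

Theorem \ref{thm:normal}, and with it Theorem \ref{thm:two}, follows from Theorem \ref{thm:simple} and the next proposition.

\begin{prop}
Let $H$ be a normal subgroup of $G$ with an abelian Sylow $p$-subgroup $Q$. If every non-abelian composition factor of $H$ of order divisible by $p$ is good, then the principal blocks of $\OO G$ and $\OO N_G(Q)$ are derived equivalent.
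\end{prop}
\begin{proof}
Factoring out $O_{p'}(G)$ changes neither principal block, and we may replace $H$ by $O^{p'}(H)$. By \cite[\S5]{FH}, $H$ is then the direct product of $O_p(H)$ and some non-abelian simple groups of order divisible by $p$. Discarding the normal subgroup $O_p(H)$ does not alter $N_G(Q)$. So we may assume that $H=\prod_jS_j^{m_j}$ and $Q=\prod_jQ_j^{m_j}$, where the $S_j$ are pairwise non-isomorphic good simple groups.

Let $X_j$ be a complex showing that $S_j$ is good. With the usual sign rule for permuting tensor factors, $X=\bigotimes_jX_j^{\otimes m_j}$ is a complex of lattices for $\prod_j\Delta_{S_j}\wr\mathfrak S_{m_j}$. This is the group of all pairs in $\Aut(H)\times N_{\Aut(H)}(Q)$ with the same image in $\Out(H)$. By conjugation on $H$, therefore, $X$ becomes a complex of lattices for
\[\Delta=\{(g,l)\in G\times N_G(Q)\mid gH=lH\}.\]
Its restriction to $H\times N_H(Q)$ is a two-sided tilting complex for the principal blocks $D=\OO Hb$ and $N=\OO N_H(Q)b'$.

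Set $A=\OO Gb$ and $A'=\OO N_G(Q)b'$, and let $\tilde X$ be $X$ induced from $\Delta$ to $G\times N_G(Q)$. Since $G=HN_G(Q)$, this complex is both $A\otimes_DX$ and $X\otimes_NA'$. It is thus a perfect generator over $A$, with
\[\RHom_A(\tilde X,\tilde X)=\RHom_D(X,X\otimes_NA')=A'.\]
So $\tilde X$ induces a derived equivalence between $A$ and $A'$, which matches up their blocks.

It remains to show that the image $C=\RHom_{\OO H}(X,k)$ of the trivial module has a non-zero component in the principal block of $N_G(Q)$. By the K\"unneth formula,
\[H^*(N_H(Q),C)=\bigotimes_j\Ext^*_{\OO[S_j\times N_{S_j}(Q_j)]}(X_j,k)^{\otimes m_j}.\]
Each factor has a trivial subquotient in even degree, so this $k[G/H]$-module has a trivial composition factor. A central idempotent of $kN_G(Q)$ acts on it through its image in $k[G/H]$. The principal block idempotent therefore does not kill it, and so does not kill $C$. Hence the principal blocks correspond.
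\end{proof}

\end{document}
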